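\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\ep}{\epsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bw}{\mathbf w}
\newcommand{\mbr}{m^{\operatorname{BR}}}
\newcommand{\ps}{\mu^{\operatorname{PS}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Leb}{Leb}
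\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rec}{rec}

\begin{document}

\title[Unipotent flows on convex cocompact quotients]{Invariant Radon measures and equidistribution for unipotent flows on convex cocompact quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the product of the unit tangent bundles of two convex cocompact hyperbolic surfaces, or the frame bundle of a convex cocompact hyperbolic $3$-manifold. Let $U$ be the diagonal horocycle flow, respectively a one-parameter unipotent flow, on $X$. We assume a Diophantine condition, which holds for all groups with algebraic entries and for almost all Schottky groups. We show that the Burger-Roblin measure is the only $U$-invariant ergodic Radon measure whose recurrence exponent exceeds a threshold given by the stabilizers of $\PSL_2(\br)$-orbits. For almost all Schottky groups the threshold is zero. The classification follows from an effective equidistribution theorem for all $U$-orbits. For almost every pair of surfaces with short boundary geodesics, we determine all ergodic Radon measures and all orbit closures.
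\end{abstract}

\maketitle

\section{Introduction}

Ratner's theorems \cite{Ra1,Ra2} describe the invariant probability measures of a unipotent flow on a homogeneous space and, if the volume is finite, the distribution of each orbit. In infinite volume the orbits are governed by infinite Radon measures. For horospherical subgroups these have been classified in great generality (\cite{Bu,Ro,Wi}; see \cite{CK} for higher rank). Much less is known for unipotent subgroups which are not horospherical. In this article we prove a measure classification theorem and an equidistribution theorem in the two smallest cases.

\medskip

Let $X=\G\ba G$, where either
\begin{itemize}
\item[(R)] $G=\PSL_2(\br)\times\PSL_2(\br)$ and $\G=\G_1\times\G_2$, or
\item[(C)] $G=\PSL_2(\bc)$.
\end{itemize}
The groups $\G_1,\G_2$ in (R), and $\G$ in (C), are torsion-free, Zariski dense and convex cocompact. Let $H\simeq\PSL_2(\br)$ be the diagonal subgroup in (R) and the group of real points in (C). Let $U=\{u_t\}$ be the upper triangular unipotent subgroup of $H$. We write $\delta(\cdot)$ for the critical exponent, and set $\delta=\delta(\G_1)+\delta(\G_2)$ in (R) and $\delta=\delta(\G)$ in (C). We denote by $\mbr$ the Burger-Roblin measure for the two-dimensional horospherical subgroup containing $U$. In (R), this is the product $\mbr_{\G_1}\times\mbr_{\G_2}$.

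\begin{thm}[\cite{MO3}, Mohammadi-Oh]\label{mo}
In case (R), let $\G_1$ be cocompact and $\G_2$ of infinite covolume. Up to a scalar and a translation by the centralizer of $U$, a conservative ergodic $U$-invariant Radon measure is either $\mbr$ or the Burger-Roblin measure of a closed $H$-orbit.
\end{thm}

The proof projects the measure to the second factor, where the horospherical classification applies. If both factors have infinite volume, the projections need not be locally finite. For instance, $\mbr$ is then not a joining in the sense of \cite{MO2}. In case (C) there is no factor at all. There $\mbr$ is known to be $U$-ergodic for $\delta>1$ (\cite{MO1}, see also \cite{MS}). For manifolds with Fuchsian ends, the $U$-orbit closures were classified in \cite{MMO1,LO}, and the $H$-invariant Radon measures on planes meeting the interior of the core in \cite{Mi}. These works do not address the uniqueness of $\mbr$ or the distribution of individual $U$-orbits.

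\medskip

Define the {\it recurrence exponent} of $x\in X$ by
\[
\rec(x)=\sup_{Q\text{ compact}}\ \limsup_{T\to\infty}\frac{\log\left(1+\Leb\{|t|\le T: xu_t\in Q\}\right)}{\log T}.
\]
If $\mu$ is $U$-invariant and ergodic, this function is $\mu$-a.e.\ equal to a constant $\rec(\mu)$. For the Burger-Roblin measure of a closed $H$-orbit, that constant is the critical exponent of the stabilizer. We therefore put
\[
\delta_0=\sup_{g\in G}\ \delta(g^{-1}\G g\cap H).
\]
So $\delta_0=0$ means that $\G_1$ and $\G_2$ have no conjugate non-elementary subgroups, respectively that $\G$ has no non-elementary Fuchsian subgroup.

In the next three theorems we assume that $\G$ is {\it Diophantine}, in the sense of \eqref{dio} below. By Lemma \ref{generic}, this holds
\begin{itemize}
\item whenever $\G$ consists of matrices with algebraic entries;
\item in case (R), for every $\G_2$ and Lebesgue almost every $\G_1$ in the Teichm\"uller space of any surface with boundary;
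\item in case (C), for Lebesgue almost every Schottky group.
\end{itemize}
In the last two situations we also have $\delta_0=0$.

\begin{thm}\label{main}
Let $\mu$ be a $U$-invariant ergodic Radon measure on $X$ with $\rec(\mu)>\delta_0$. Then $\delta-1>\delta_0$, and $\mu$ is a constant multiple of $\mbr$. Conversely, if $\delta-1>\delta_0$, then $\mbr$ is conservative and ergodic, and $\rec(\mbr)=\delta-1$.
\end{thm}

When $\delta_0=0$, any polynomial rate of recurrence, along however sparse a sequence of times, thus characterizes $\mbr$. The theorem follows from an estimate which holds for every orbit.

\begin{thm}\label{equi}
Suppose $\delta-1>\delta_0$. There are Radon measures $\sigma_x$ on $\br$, depending continuously on $x\in X$ and satisfying $\sigma_x(I)\ll|I|^{\delta-1}$ for all intervals $I$, with the following property. For each $f\in C_c^\infty(X)$ there is $\kappa\in(0,1)$ such that, for all $\ep>0$, all $x\in X$ and all intervals $I$ of length $T\ge1$,
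\[
\int_If(xu_t)\,dt=\sigma_x(I)\,\mbr(f)+O_{f,\ep}\Big(T^{\delta_0+\ep}\big(1+T^{-\delta_0}\sigma_x(I)\big)^{1-\kappa}\Big).
\]
\end{thm}

The measure $\sigma_x$ is the slice of the Patterson-Sullivan measure along $xU$. The error is smaller than $\sigma_x(I)$ by a power of $T$ as soon as the orbit segment spends time $T^{\delta_0+\ep'}$ in a fixed compact set, for some $\ep'>0$.

If the limit set is thick, the hypothesis on recurrence can be dropped. A limit point is called {\it buried} if it lies on the boundary of no component of the domain of discontinuity.

\begin{thm}\label{thick}
\leavevmode
\begin{enumerate}
\item There is an absolute constant $\ell_*>0$ with the following property. In case (R), suppose that the boundary geodesics of both convex cores are shorter than $\ell_*$, and that $\delta_0<9/10$. Then every $U$-orbit is closed or is dense in $\supp\mbr$. Every $U$-invariant ergodic Radon measure is carried by a closed $U$-orbit or is a multiple of $\mbr_{\G_1}\times\mbr_{\G_2}$.
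\item In case (C), suppose that $\G$ is acylindrical of infinite covolume and that $\delta_0=0$. If $g(\infty)$ is a buried limit point, then $\G gU$ is dense in $\supp\mbr$. Every $U$-invariant ergodic Radon measure carried by such orbits is a multiple of $\mbr$.
\end{enumerate}
\end{thm}

Outside Theorem \ref{thick} we make no claim about measures with $\rec(\mu)\le\delta_0$. We also do not treat cusps or the group $\PSL_2(\bc)\times\PSL_2(\bc)$, both of which are allowed in \cite{MO3}.

The main ingredient is Proposition \ref{key}. It says that an orbit segment which returns to a compact set at nearly the maximal rate cannot concentrate on a set that is thin in the direction of the centralizer of $U$. Its proof uses Ratner's polynomial divergence, but replaces the ergodic theorem by entropy inequalities which come from the maximality of the rate. We apply it to $X$, and then again to the set of orbits on which $\sigma_x$ vanishes. The second application lowers the threshold from near $\delta-1$ to $\delta_0$.

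Several ideas are borrowed. The passage from a closing lemma to large dimension and then to mixing is the plan of Lindenstrauss, Mohammadi and Wang \cite{LMW} in finite volume. We use Shmerkin's inverse theorem \cite{Sh}; the idea of applying such a theorem to two nearby directions appears in \cite{Or,Wu2}. The auxiliary Lemma \ref{slice} is a slicing bound of the kind conjectured by Furstenberg (cf.\ \cite{Sh,Wu1,SU}). Lemma \ref{mean}, which combines Marstrand's argument with mixing, is a form of the absolute continuity theorems of \cite{ARW,JS}.

\section{Return times to thin sets}

\subsection{Notation and statement}
We replace $\PSL_2$ by $\SL_2$ and $\G$ by its preimage, which does not change $X$. Let $\bA=\br\oplus\br\iota$ be the algebra $\br\times\br$ with $\iota=(1,-1)$ in case (R), and $\bc$ with $\iota=i$ in case (C). Then $G=\SL_2(\bA)$ and $H=\SL_2(\br)$. For $z\in\bA$ and real $t,r,s$, put
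\[
n_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad u_t=n_t,\qquad v_r=n_{\iota r},\qquad a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix}.
\]
Distances in $X$ come from a left invariant Riemannian metric on $G$.

The Lie algebra of $G$ is $\mathfrak h\oplus\fr$, where $\fr=\iota\mathfrak h$. An element of $\fr$ acts on $\bA$ as a vector field $\iota w(z)\partial_z$, and we identify it with the real polynomial $w(t)=w_0+w_1t+w_2t^2$. The exponential of the constant $r$ is $v_r$, and
\[
(\Ad(u_{t'})w)(t)=w(t-t'),\qquad(\Ad(a_s)w)(t)=e^sw(e^{-s}t).
\]

The group $G$ acts linearly on $W=\br\,\mathrm{Id}\oplus\fr\subset M_2(\bA)$ by $g\cdot\bw=g\bw\bar g^{-1}$, where $\bar\iota=-\iota$. The stabilizer of $\mathrm{Id}$ is $H$, and $\br_{>0}\exp(\fr)\cdot\mathrm{Id}$ is a neighborhood of $\mathrm{Id}$. We call $\G$ {\it Diophantine} if there is $L\ge1$ such that
\begin{equation}\label{dio}
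\dist(\bw,W^F)\le T^L\max_{\gamma\in F}\|\gamma\cdot\bw-\bw\|
\end{equation}
for all $T\ge2$, all $\bw\in W$ and all non-empty $F\subset\{\gamma\in\G:\|\gamma\|\le T\}$. Here $W^F$ is the space of vectors fixed by $F$. We assume this until \S\ref{diosec}.

Let $\Lambda$ be the limit set of $\G$; in case (R) it is the product of the two limit sets. For $x=\G g$, set $\Lambda_x=\{z\in\bA:g(z)\in\Lambda\}$. Then $\Lambda_{xn_z}=\Lambda_x-z$ and $\Lambda_{xa_s}=e^{-s}\Lambda_x$. Let $\ps_x$ be the leafwise Patterson-Sullivan measure on $\Lambda_x$ (the product of two such measures in case (R)). We use the following standard consequences of convex cocompactness, in which $Q\subset X$ is compact.
\begin{itemize}
\item[(G1)] $\dist(0,\Lambda_x)\ll_Q1$ for $x\in Q$.
\item[(G2)] Let $x\in Q$ and $s\ge0$. If one of the points $xa_s$, $xu_{\pm e^s}$ is in $Q$, then $xa_{s'}$, $0\le s'\le s$, lies in a compact set depending only on $Q$.
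\item[(G3)] There is a compact set $Q_0$ containing every $x$ for which both $0$ and some real $t$ with $|t|\ge1$ are within $1/10$ of $\Lambda_x$.
\item[(G4)] $\ps_x(B(z,\rho))\asymp\rho^\delta$ for $x\in Q$, bounded $z\in\Lambda_x$ and $\rho\le1$.
\end{itemize}

Let $\cN(x,I,\rho)$ be the least number of intervals of length $\rho$ that cover $\{t\in I:\dist(t,\Lambda_x)\le\rho\}$. For a non-empty $H$-invariant set $\cS\subset X$, put $\cN_\cS(T)=\max_{x\in\cS}\cN(x,[0,T],1)$. Rescaling gives $\cN(x,I,\rho)\le\cN_\cS(|I|/\rho)$ for $x\in\cS$, and hence $\cN_\cS(TT')\le\cN_\cS(T)\cN_\cS(T')$ for $T,T'\ge1$. So the limit $\alpha(\cS)=\lim_{T\to\infty}\log\cN_\cS(T)/\log T$ exists, and
\begin{equation}\label{cover}
\cN_\cS(T)\ge T^{\alpha(\cS)},\qquad\cN(x,I,\rho)\ll_\ep(|I|/\rho)^{\alpha(\cS)+\ep}\quad(x\in\cS,\ \rho\le|I|).
\end{equation}
By (G1), for $\rho\geq1$ the second bound also applies to the covering numbers of $\{t\in I:xu_t\in Q\}$.

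A set $\cB\subset X$ is {\it $(\rho,\theta)$-thin} if for every $y\in X$,
\[
\Leb\{|r|\le1:\dist(yv_ru_ta_s,\cB)\le\rho\text{ for some }|t|,|s|\le1\}\le\rho^\theta.
\]
For the rest of this section, fix an $H$-invariant set $\cS$ with $\alpha:=\alpha(\cS)>\delta_0$. Choose $\alpha'$ with $\max(\delta_0,\alpha/2)<\alpha'<\alpha$, and put
\[
\eta=\frac{\alpha-\alpha'}{300(L+5)}.
\]
Our goal is the following.

\begin{prop}\label{key}
For every compact $Q\subset X$ and $\theta>0$ there is $\ep_0>0$ such that the following holds for all large $T$. If $x\in\cS$ and $\cB\subset Q$ is $(T^{-\eta},\theta)$-thin, then $\{t\in[0,T]:xu_t\in\cB\}$ is covered by $T^{\alpha-\ep_0}$ unit intervals.
\end{prop}

We need two counting lemmas and a lemma on entropy.

\subsection{Counting near a plane}
Let $o=i\in\bH^2$ and $H_\ell=\{h\in H:d(o,ho)\le\ell\}$. Let $\cK\subset G$ be compact.

\begin{lem}\label{count}
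If $\G g\in\cS$, then $\#\{\gamma\in\G:\gamma\cK\cap gH_\ell\ne\emptyset\}\ll_{\cK,\ep}e^{(\alpha+\ep)\ell}$.
\end{lem}

\begin{proof}
Up to a bounded factor on the right, each element of $H_\ell$ equals $h_0a_{-k}u_t$, where $h_0$ is the identity or the Weyl element, $0\le k\le\ell$ is an integer, and $|t|\le e^k$. By \eqref{cover}, the times $|t|\le e^k$ at which $\G gh_0a_{-k}u_t$ lies in a given compact set are covered by $O(e^{(\alpha+\ep)k})$ unit intervals. Each interval accounts for $O(1)$ elements $\gamma$.
\end{proof}

The Diophantine condition is used only in the next lemma.

\begin{lem}\label{close}
Let $g,g'\in\cK$ with $\G g,\G g'\in\cS$, and let $k$ be large. Suppose that every $\gamma$ in a set $F\subset\G$ satisfies $\gamma g=g'\exp(w)h$ for some $w\in\fr$ and $h\in H$ with
\[
\|w\|\ll e^{-(L+5)k},\qquad d(o,ho)=k+O(1).
\]
Then $|F|\ll e^{\alpha'k}$.
\end{lem}

\begin{proof}
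Fix $\gamma_*\in F$. Elements of $F$ have norm $\asymp e^{k/2}$, and they and their inverses act on $W$ with norm $O(e^k)$. So each $\gamma_*^{-1}\gamma$ has norm $O(e^k)$ and moves $g\cdot\mathrm{Id}$ by $O(e^{-(L+4)k})$. By \eqref{dio}, these elements have a common fixed vector within $O(e^{-4k})$ of $g\cdot\mathrm{Id}$. After rescaling, this vector is $g_1\cdot\mathrm{Id}$ with $g_1=g\exp(O(e^{-4k}))$. The coset $\gamma g_1H$ is then independent of $\gamma\in F$, and equals $g_1'H$ with $g_1'=g'\exp(O(e^{-3k}))$.

Write $\gamma g_1=g_1'h_\gamma$ and $h_*=h_{\gamma_*}$. Then $d(o,h_\gamma o)=k+O(1)$ and
\[
h_*^{-1}h_\gamma\in\Delta:=g_1^{-1}\G g_1\cap H.
\]
Moreover $\gamma$ is at bounded distance from $g'h_\gamma$, and $\gamma^{-1}$ from $gh_\gamma^{-1}$. By Lemma \ref{count}, a ball of radius $\ell$ in $\bH^2$ contains $h_\gamma o$ for only $O(e^{(\alpha+\ep)\ell})$ elements $\gamma\in F$, and likewise for $h_\gamma^{-1}o$.

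Let $P(z,\xi)$ be the Poisson kernel, normalized by $P(o,\xi)=1$. Let $0\le j\le k$. The points at distance $k+O(1)$ from $o$ whose direction makes an angle $\asymp e^{-j}$ with $\xi$ (or a smaller angle, if $j=\lfloor k\rfloor$) lie in a ball of radius $k-j+O(1)$. They satisfy $P(z,\xi)\ll e^{2j-k}$. Taking $\ep<2\alpha'-\alpha$, we get for either sign and every $\xi$
\begin{equation}\label{poisson}
\sum_{\gamma\in F}P(h_\gamma^{\pm1}o,\xi)^{\alpha'}\ll\sum_{0\le j\le k}e^{(\alpha+\ep)(k-j)+\alpha'(2j-k)}\ll e^{\alpha'k}.
\end{equation}

Since $\delta(\Delta)<\alpha'<1$, the group $\Delta$ is not cocompact and has an invariant conformal density $(\nu_z)_{z\in\bH^2}$ of dimension $\alpha'$ \cite{Su}. (Take a limit of the normalized measures $\sum_{h\in\Delta}e^{-\alpha'd(z,hz')}\mathrm{Dirac}_{hz'}$ as $z'\to\infty$ in $\Delta\ba\bH^2$.) The total mass $\Phi(z)$ of $\nu_z$ is positive and $\Delta$-invariant. Integrating \eqref{poisson} against $\nu_o$, and against the image of $\nu_{h_*^{-1}o}$ under $h_*$, gives
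\begin{align*}
|F|\,\Phi(h_*^{-1}o)&=\textstyle\sum_\gamma\Phi(h_\gamma^{-1}o)\ll e^{\alpha'k}\Phi(o),\\
|F|\,\Phi(o)&=\textstyle\sum_\gamma\Phi(h_*^{-1}h_\gamma o)\ll e^{\alpha'k}\Phi(h_*^{-1}o).
\end{align*}
Multiply the two inequalities.
\end{proof}

\subsection{A lemma on entropy}
A set of integers in $[0,2^M)$ is {\it uniform in base $2^D$}, with branching numbers $R_s$ $(0\le s<M/D)$, if whenever it meets a $2^D$-adic interval of generation $s$, it meets exactly $R_s$ of its children. We use the following case of Shmerkin's inverse theorem.

\begin{thm}[\cite{Sh}, Theorem 2.1]\label{inverse}
Given $\varepsilon>0$ and $D_0$, there are $D\ge D_0$ and $\varepsilon'>0$ such that the following holds for all large multiples $M$ of $D$. Let $A$ be a non-empty set of integers in $[0,2^M)$, and $\nu$ a probability measure on the integers in $[0,2^M)$, with $\|1_A*\nu\|_2\ge2^{-\varepsilon'M}\|1_A\|_2$. Then, after translating $A$ and $\nu$, there are non-empty sets $A_1\subset A$ and $B\subset\supp\nu$, uniform in base $2^D$ with branching numbers $R'_s$ and $R''_s$, such that $\nu(B)\ge2^{-\varepsilon M}$ and, for each $s$, either $R''_s=1$ or $R'_s\ge2^{(1-\varepsilon)D}$.
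\end{thm}

We write $\Ent$ for Shannon entropy and put $[Y]_j=\lfloor e^jY\rfloor$ for $j\in\br$. For vectors and group elements this is applied to each coordinate. All random variables take finitely many values.

\begin{lem}\label{flat}
Given $\theta>0$ and $C>1$, there is $\ep>0$ such that the following holds for large $m$. Let $\cF,Y,Y',Z$ be random variables with $Y,Y',Z\in[-C,C]$. Suppose that each value of $\cF$ specifies a point $y\in\cS$ and a real polynomial $\phi$ of degree at most two, with $\|\phi\|\le C$ and $\|\phi'\|\ge1/C$, such that
\[
\dist(Z,\Lambda_y)\le Ce^{-m},\qquad|Y'-Y-\phi(Z)|\le Ce^{-m}.
\]
If $\Ent([Z]_m\mid[Y]_m,\cF)$ and $\Ent([Z]_m\mid[Y']_m,\cF)$ are both at least $(\alpha-\ep)m$, then $\Ent([Y]_m\mid\cF)\ge(1-\theta)m$.
\end{lem}

\begin{proof}
Suppose there are counterexamples with $m\to\infty$ and $\ep\to0$. We omit the subscript $m$. Let $S$ be the set of points of $e^{-m}\mathbb Z\cap[-2C,2C]$ within $2Ce^{-m}$ of $\Lambda_y$. It contains $e^{-m}[Z]$, and $|S|\le e^{\alpha m+o(m)}$ by \eqref{cover}.

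The variable $-\log\mathbb P([Z]\mid[Y],\cF)$ exceeds $\log|S|+u$ with probability at most $e^{-u}$, and its mean is at least $\alpha m-o(m)$. The same holds with $Y'$. Hence, with probability $1-o(1)$,
\begin{equation}\label{atoms}
\mathbb P([Z]\mid[Y],\cF)\le e^{-\alpha m+o(m)},\qquad\mathbb P([Z]\mid[Y'],\cF)\le e^{-\alpha m+o(m)},
\end{equation}
and also $\mathbb P([Y']\mid\cF)\ge e^{-2m}$. Since the conclusion fails, Markov's inequality gives $\mathbb P([Y]\mid\cF)\ge e^{-(1-\theta/2)m}$ with probability at least $\theta/2$. Condition on a value of $\cF$ for which all these events hold together with probability at least $\theta/3$.

On a subevent of probability $\gg m^{-2}$, the probabilities of the values of $[Y]$ and $[Y']$ are within a factor two of fixed numbers $a$ and $a'$. These values form sets $A$ and $A'$ with
\[
|A|\le2/a\ll e^{(1-\theta/2)m},\qquad|A'|\le2/a'.
\]
By \eqref{atoms}, each triple $([Y],[Z],[Y'])$ occurring on this subevent has probability at most $\min(a,a')e^{-\alpha m+o(m)}$. So there are at least $\max(|A|,|A'|)e^{\alpha m-o(m)}$ such triples. Since $[Y']=[Y]+e^m\phi(Z)+O(1)$, it follows that $|S|=e^{\alpha m+o(m)}$. Let $\nu$ be the image of the uniform measure on $S$ under $t\mapsto[\phi(t)]$. By Cauchy-Schwarz, the number of triples is $\ll|S|\,\|1_A*\nu\|_2|A'|^{1/2}$. Therefore
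\[
\|1_A*\nu\|_2\ge e^{-o(m)}\|1_A\|_2.
\]
Apply Theorem \ref{inverse} with $\varepsilon$ small, $D_0$ large and $M=m/\log2+O_D(1)$.

The preimage of a $2^D$-adic interval $J$ under $[\phi]$ consists of at most two intervals on which $\phi$ is monotone. Cut each into $2^D$ equal parts. By \eqref{cover}, only $O(2^{(\alpha+\varepsilon/2)D})$ parts meet $S$. As $\phi'$ is affine, the image of each part meets $O(1)$ children of $J$. Thus $R''_s\le2^{(\alpha+\varepsilon)D}$ for all $s$.

By \eqref{cover} again, the interval on which $|\phi'|\le2^{-3\varepsilon M/\alpha}$ contains a proportion at most $2^{-2\varepsilon M}$ of $S$. On the rest of $S$, the map $[\phi]$ is $O(2^{3\varepsilon M/\alpha})$-to-one. Thus $\prod_sR''_s=|B|\ge2^{(\alpha-O(\varepsilon))M}$.

It follows that $R''_s>1$ for all but a proportion $O(\varepsilon)$ of the indices $s$. Hence $|A|\ge\prod_sR'_s\ge2^{(1-O(\varepsilon))M}$, where the implied constant depends only on $\alpha$. For small $\varepsilon$ this contradicts the upper bound on $|A|$.
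\end{proof}

\subsection{Proof of Proposition \ref{key}}
Suppose that the proposition fails. Then, along a sequence $n\to\infty$ and with $K=\eta n$, there are points $x=\G g_x\in\cS$, $(e^{-K},\theta)$-thin sets $\cB\subset Q$, and $1$-separated sets $E\subset[0,e^n]$ such that
\[
|E|\ge e^{\alpha n-o(n)},\qquad xu_\tau\in\cB\quad(\tau\in E).
\]
We say that one quantity {\it determines} another if, given the first, the second takes $O(1)$ values.

By \eqref{cover}, $E$ has diameter $e^{n-o(n)}$. So (G2) provides a compact set $\cK\subset G$, depending only on $Q$, and elements $\beta_\ell(\tau)\in\G$ such that
\[
g_\ell(\tau):=\beta_\ell(\tau)\,g_xu_\tau a_\ell\in\cK\qquad(\tau\in E,\ 0\le\ell\le n/2).
\]
Since $u_\tau a_\ell=a_\ell u_{e^{-\ell}\tau}$ and $\G$ is discrete, $\beta_\ell(\tau)$ and $[\tau]_{-\ell}$ determine each other. In particular, $\beta_\ell$ takes at most $e^{\alpha(n-\ell)+o(n)}$ values. Put $\gamma_\ell=\beta_0\beta_\ell^{-1}$, so that
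\[
g_0(\tau)a_\ell=\gamma_\ell(\tau)g_\ell(\tau).
\]

Call a pair $(\tau,\tau')$ {\it close} if
\[
\omega:=g_0(\tau)^{-1}g_0(\tau')=\exp(w)h,\qquad w\in\fr,\ h\in H,\quad\|w\|,\|h-e\|\le e^{-10K}.
\]
Call it {\it split} if it is close and there is $s\le n/2$ with
\begin{equation}\label{split}
|w_1|e^s+|w_2|e^{2s}=1,\qquad|h_{21}|e^s\le1.
\end{equation}
The two orbits of a split pair separate along $\{v_r\}$ no later than they separate along $H$.

\medskip\noindent{\it Step 1: there are at least $|E|/4$ disjoint split pairs.}
If not, remove a maximal disjoint family. As $\dim G=6$, the remaining times contain a set $E'$ with $|E'|\ge e^{\alpha n-61K}$ in which every pair is close and no pair is split.

Suppose $\tau,\tau'\in E'$ and $\gamma_s(\tau)=\gamma_s(\tau')$. Then $a_{-s}\omega a_s=g_s(\tau)^{-1}g_s(\tau')$ is bounded. Since $|\omega_{21}|\asymp|h_{21}|+|w_2|$, we get $|h_{21}|\ll e^{-s}$. The pair is not split, so $|w_1|\ll e^{-s}$ and $|w_2|\ll e^{-2s}$. Hence
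\begin{equation}\label{sameplane}
g_s(\tau')=g_s(\tau)\exp(w')h_0,\qquad w'\in\fr,\ \|w'\|\ll e^{-s},\quad h_0\in H\text{ bounded}.
\end{equation}
Let $s\le s'\le\min(2s,n/2)$. By \eqref{sameplane}, the element $(\gamma_s^{-1}\gamma_{s'})(\tau')\,g_{s'}(\tau')=g_s(\tau')a_{s'-s}$ is at bounded distance from $g_s(\tau)h_0a_{s'-s}$. By Lemma \ref{count}, each value of $\gamma_s$ on $E'$ is therefore compatible with at most $e^{\alpha(s'-s)+o(n)}$ values of $\gamma_{s'}$. As all pairs are close, $\gamma_K$ takes $O(1)$ values on $E'$. After boundedly many steps we find that, for $s=n/4$, $\gamma_s$ takes at most $e^{\alpha s+o(n)}$ values on $E'$.

Let $s=n/4$ and $k=s/(L+5)$. The pair $(\gamma_s,\beta_{s+k})$ takes at most $e^{\alpha(n-k)+o(n)}$ values on $E'$. Restrict to a most frequent value, and let $F$ be the set of values then taken by $\beta_s\beta_{s+k}^{-1}$. Since $\beta_0=\gamma_s\beta_s$ determines $\tau$,
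\[
|F|\ge e^{\alpha k-62K}=e^{\alpha'k+13K}.
\]
Fix one of these times $\tau_0$, and put $g=g_{s+k}(\tau_0)$ and $g'=g_s(\tau_0)$. For any other such time $\tau$ we have $g_{s+k}(\tau)=gu_t$ with $t$ bounded. By \eqref{sameplane}, the corresponding $\gamma\in F$ satisfies $\gamma gu_t=g_s(\tau)a_k=g'\exp(w')h_0a_k$. Lemma \ref{close} now gives $|F|\ll e^{\alpha'k}$, a contradiction.

\medskip\noindent{\it Step 2: the choice of a scale.}
Let $\ep\in(0,1)$ be given by Lemma \ref{flat} for $\theta/4$ and for a constant $C$ which is large compared with the implied constants in the geometric estimates of Step 3. Those constants depend only on $\cK$. Fix an integer $R$ with $\theta R/2>25/\ep+3$, and put $m=K/R$.

For a split pair, the number $s$ in \eqref{split} is at least $4K$. For $2\le i<R$, let $\ell_i$ be the integer part of the solution $\ell$ of $|w_1|e^\ell+|w_2|e^{2\ell}=e^{-im}$. Then
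\begin{equation}\label{levels}
2K\le\ell_i\le s-m,\qquad\ell_i-\ell_{i+1}\ge m/2-1.
\end{equation}
Keeping a proportion $e^{-o(n)}$ of the pairs from Step 1, we may assume that the $\ell_i$ do not depend on the pair, and that $g_0(\tau)$ and each $g_{\ell_i}(\tau)$ stay in balls of a small fixed radius.

From now on $(\tau,\tau')$ is a uniformly random pair from this family. Thus $\tau'$ is a function of $\tau$, and both have entropy $\alpha n-o(n)$. Let $p$ record $w_1$ and $w_2$ with relative precision $e^{-m}$, where a number of absolute value less than $e^{-2n}$ is recorded as $0$. Then $\Ent(p)\le2m+o(n)$, so $\Ent(\tau\mid p)\ge\alpha n-2m-o(n)$. By \eqref{cover},
\[
\Ent([\tau]_{-\ell'}\mid[\tau]_{-\ell},p)\le\alpha(\ell-\ell')+o(n)\qquad(0\le\ell'\le\ell\le n).
\]
For $i$ in one residue class modulo $3$, the intervals $[\ell_i-m,\ell_i]$ are disjoint. The chain rule therefore gives
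\[
\sum_i\Big(\alpha m-\Ent([\tau]_{m-\ell_i}\mid[\tau]_{-\ell_i},p)\Big)\le6m+o(n),
\]
and each term is at least $-o(n)$. The same holds for $\tau'$. So for all but $25/\ep$ indices $i$, the level $\ell=\ell_i$ satisfies
\begin{equation}\label{free}
\begin{aligned}
\Ent([\tau]_{m-\ell}\mid[\tau]_{-\ell},p)&\ge(\alpha-\ep/2)m,\\
\Ent([\tau']_{m-\ell}\mid[\tau']_{-\ell},p)&\ge(\alpha-\ep/2)m.
\end{aligned}
\end{equation}

Put $d_\vartheta=\operatorname{diag}(e^{\iota\vartheta/2},e^{-\iota\vartheta/2})$. In local coordinates, write $g_0(\tau)=g_*\zeta v_ru_ta_s$, where $g_*$ is fixed and $\zeta$ is the product of a lower unipotent element and some $d_\vartheta$. Since $\cB$ is thin, $[r]_K$ takes $O(e^{(1-\theta)K})$ values given $[\zeta]_K$. By the chain rule, for at least $\theta R/2$ indices $0\le i<R$, the number $j=im$ satisfies
\begin{equation}\label{sparse}
\Ent([r]_{j+m}\mid[r]_j,[\zeta]_K)\le(1-\theta/2)m.
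\end{equation}
By the choice of $R$, some $i\ge2$ satisfies both \eqref{free} and \eqref{sparse}. Fix it, and put
\[
\ell=\ell_i,\quad j=im,\quad\lambda=e^{-\ell-j},\quad\beta=\beta_\ell(\tau),\quad\gamma=\gamma_\ell(\tau).
\]

\medskip\noindent{\it Step 3: two orbits crossing in a tube.}
In local coordinates, write $g_\ell(\tau)=g_{**}\exp(c)\,b\,u_Z$, where $g_{**}$ is fixed, $c\in\fr$, $b\in H$ is lower triangular, and $Z\in\br$. The pair $(c,b)$ depends only on $g_\ell(\tau)U=\beta g_xa_\ell U$. So $c$, $b$ and $Z-e^{-\ell}\tau$ are functions of $\beta$. We call
\[
\Theta=([c]_{\ell+j},[b]_m)
\]
the {\it tube} of $\tau$. For each tube, fix one of the elements $g_{**}\exp(c)b$ occurring in it, and call it $\hat g$. Then $\G\hat g\in\cS$ and
\begin{equation}\label{tube}
g_\ell(\tau)=\hat g\exp(\lambda q)\,h_1u_Z,\qquad\|q\|\ll1,\quad\|h_1-e\|\ll e^{-m},
\end{equation}
where $q\in\fr$ and $h_1\in H$ are functions of $\beta$. Since $xu_\tau\in Q$, the set $\Lambda_{\G g_\ell(\tau)}$ has a point of size $O(e^{-\ell})$. Hence
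\begin{equation}\label{onlimit}
\dist(Z,\Lambda_{\G\hat g})\ll e^{-m}.
\end{equation}

Let $\pi(t)=e^{j+\ell}w_1t+e^{j+2\ell}w_2t^2$, computed from the values recorded by $p$. Then $\|\pi\|\asymp1$. By \eqref{split} and \eqref{levels}, $a_{-\ell}\omega a_\ell$ is the product of $\exp(\lambda(\pi+O(e^{-m})))$ and an element of $H$ within $O(e^{-m})$ of $e$. Therefore
\begin{equation}\label{cross}
\begin{gathered}
g':=g_\ell(\tau)\,a_{-\ell}\omega a_\ell=\hat g\exp(\lambda q')\,h_1'u_Z,\qquad\|h_1'-e\|\ll e^{-m},\\
q'(t)=q(t)+\pi(t-Z)+O(e^{-m})\quad(|t|\le1),
\end{gathered}
\end{equation}
with $q'\in\fr$ and $h_1'\in H$.

We have $g'=\beta'g_xu_{\tau'}a_\ell$, where $\beta'=\gamma^{-1}\beta_0(\tau')\in\G$. As $g'$ is bounded, $\beta'$ and $[\tau']_{-\ell}$ determine each other. The $(c,b)$-coordinates of $g'$ are functions of $\beta'$, and differ from those of $g_\ell(\tau)$ by $O(\lambda)$ and $O(e^{-m})$ respectively. So $\beta'$ determines $\Theta$. By \eqref{cross}, $q'$ is a function of $(\beta',\Theta)$, and so is $Z-e^{-\ell}\tau'$ up to $O(e^{-m})$. Thus \eqref{free} implies
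\begin{equation}\label{indep}
\Ent([Z]_m\mid\Theta,q,p),\ \ \Ent([Z]_m\mid\Theta,q',p)\ \ge\ (\alpha-\ep/2)m-O(1).
\end{equation}

By \eqref{tube}, the element $\gamma^{-1}g_0(\tau)=g_\ell(\tau)a_{-\ell}$ is at bounded distance from $\hat gh_1u_Za_{-\ell}$. Lemma \ref{count} gives $\Ent(\gamma\mid\Theta)\le\alpha\ell+o(n)$. On the other hand, $\gamma\beta=\beta_0(\tau)$ determines $\tau$, and $\Ent(\beta)\le\alpha(n-\ell)+o(n)$. So $\Ent(\gamma\mid\beta)\ge\alpha\ell-o(n)$, and
\begin{equation}\label{maximal}
\Ent(\gamma\mid\Theta)-\Ent(\gamma\mid\beta)=o(n).
\end{equation}

\medskip\noindent{\it Step 4: thinness inside a tube.}
Let $\tau_1,\tau_2$ have the same $(\Theta,\gamma)$, and index their coordinates accordingly. By \eqref{tube},
\[
g_\ell(\tau_1)^{-1}g_\ell(\tau_2)=\exp(\lambda q_{12})h_{12},
\]
where $q_{12}\in\fr$ is bounded, $q_{12}(0)=(q_2-q_1)(Z_1)+O(e^{-m})$, and $h_{12}\in H$ is within $O(e^{-m})$ of $u_{Z_2-Z_1}$. Conjugating by $a_\ell$ gives
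\[
g_0(\tau_1)^{-1}g_0(\tau_2)=\exp\big(e^{-j}q_{12}(0)+O(e^{-\ell})\big)\,a_\ell h_{12}a_{-\ell}.
\]
The left side is near $e$. So the upper right entry of $h_{12}$ is $O(e^{-\ell})$, and $|Z_2-Z_1|\ll e^{-m}$. The lower left entry of $a_\ell h_{12}a_{-\ell}$ is $O(e^{-\ell})$, so this element is within $O(e^{-\ell})$ of some $u_ta_s$. In the coordinates of Step 2 we obtain
\[
\dist(\zeta_1,\zeta_2)\ll e^{-\ell},\qquad r_2-r_1=e^{s_1-j}(q_2-q_1)(Z_1)+O(e^{-j-m}).
\]
Let $t_0=t_0(\Theta,\gamma)$ be one of the values of $Z$ occurring with $(\Theta,\gamma)$. We have shown that $(\Theta,\gamma)$ determines $([\zeta]_K,[r]_j)$, and that $(\Theta,\gamma,[r]_{j+m})$ determines $[q(t_0)]_m$. By \eqref{sparse},
\begin{equation}\label{low}
\Ent([q(t_0)]_m\mid\Theta,\gamma)\le(1-\theta/2)m+O(1).
\end{equation}

\medskip\noindent{\it Step 5: conclusion.}
Let $\tilde\gamma$ be a random variable which, given $\beta$, has the same law as $\gamma$ and is independent of $\tau$. Put
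\[
\tilde t=t_0(\Theta,\tilde\gamma),\qquad\cF=(\Theta,\tilde\gamma,p),\qquad Y=q(\tilde t\,),\qquad Y'=q'(\tilde t\,).
\]
The pairs $(\beta,\tilde\gamma)$ and $(\beta,\gamma)$ have the same law, and $\Theta$ and $q$ are functions of $\beta$. So \eqref{low} gives $\Ent([Y]_m\mid\cF)\le(1-\theta/2)m+O(1)$.

The mutual information of $\tilde\gamma$ and $\tau$ given $\Theta$ is the left side of \eqref{maximal}. All variables in \eqref{indep} are functions of $\tau$. Hence conditioning also on $\tilde\gamma$ lowers those two entropies by only $o(n)$. For large $n$ we get
\[
\Ent([Z]_m\mid[Y]_m,\cF),\ \ \Ent([Z]_m\mid[Y']_m,\cF)\ \ge\ (\alpha-\ep)m.
\]
By \eqref{onlimit} and \eqref{cross}, Lemma \ref{flat} applies with $y=\G\hat g$ and $\phi(t)=\pi(\tilde t-t)$. It yields $\Ent([Y]_m\mid\cF)\ge(1-\theta/4)m$. This contradiction proves the proposition. \qed

\begin{cor}\label{notthin}
Let $\alpha''<\alpha$ and $\theta>0$. For small $\rho$, the set
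\[
\cB_\rho=\{y\in\cS\cap Q_0:\ \dist(0,\Lambda_y)\le\rho,\ \ \cN(y,[0,1],\rho)\ge\rho^{-\alpha''}\}
\]
is not $(\rho,\theta)$-thin.
\end{cor}

\begin{proof}
Let $T=\rho^{-1/\eta}$. By \eqref{cover}, some $x\in\cS$ has $\cN(x,[0,T],\rho)\ge(T/\rho)^\alpha$. Cover $\{t\in[0,T]:\dist(t,\Lambda_x)\le\rho\}$ by intervals $[t_i,t_i+1]$, where the $t_i$ belong to this set and are $1$-separated. The set has diameter at least $2$ by \eqref{cover}, so $xu_{t_i}\in Q_0$ by (G3). If $\cB_\rho$ is thin, separate the $t_i$ according to whether $xu_{t_i}\in\cB_\rho$. Proposition \ref{key} and \eqref{cover} give
\[
(T/\rho)^\alpha\ll_\ep T^{\alpha-\ep_0}\rho^{-\alpha-\ep}+T^{\alpha+\ep}\rho^{-\alpha''},
\]
which is false for small $\ep$ and $\rho$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{equi} and \ref{thick}}

We first bound the maximal rate of return.

\begin{lem}\label{slice}
We have $\delta-1\le\alpha(X)\le\max(\delta-1,\delta_0)$.
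\end{lem}

\begin{proof}
For $y$ in a compact set, the $\rho$-neighborhood of $\Lambda_y$ has area $\asymp\rho^{2-\delta}$ inside a large fixed square, by (G4). Fubini's theorem gives the lower bound.

If the upper bound fails, choose $\alpha''$ with $\max(\delta-1,0)<\alpha''<\alpha(X)$, and form $\cB_\rho$ for $\cS=X$. Suppose $yv_ru_ta_s$ is within $\rho$ of $\cB_\rho$, with $|r|,|t|,|s|\le1$. Then $y$ lies in a fixed compact set, and the segment $[-5,5]+\iota r$ meets the $O(\rho)$-neighborhood of $\Lambda_y$ in length $\gg\rho^{1-\alpha''}$. By Fubini's theorem, these $r$ form a set of measure $O(\rho^{1+\alpha''-\delta})$. This contradicts Corollary \ref{notthin}.
\end{proof}

In \S\ref{zerosec} and \S\ref{equisec} we assume $\delta-1>\delta_0$, and write $\alpha=\delta-1=\alpha(X)$.

\subsection{Functions of mean zero}\label{zerosec}
We use exponential mixing in the following form, for a suitable normalization of $\ps$.

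\begin{thm}[\cite{SW}]\label{mix}
There are $\kappa_0>0$ and $l\in\mathbb N$ such that for $f\in C_c^\infty(X)$, $\phi\in C_c^\infty(\bA)$, $s\ge0$ and $y$ in a compact set,
\[
e^{(2-\delta)s}\int_\bA\phi(z)f(yn_za_{-s})\,dz=\ps_y(\phi)\,\mbr(f)+O\big(e^{-\kappa_0s}\|f\|_{C^l}\|\phi\|_{C^l}\big).
\]
The implied constant depends only on the compact set and on the supports.
\end{thm}

Theorem 1.2 of \cite{SW} is the corresponding asymptotic for matrix coefficients. The form above follows by the usual thickening of $\phi$ along the lower triangular subgroup. In case (R) one applies it in each factor, after expanding $f$ and $\phi$ in Fourier series in product charts. Note that $\mbr(f(\cdot\,a_{-s}))=e^{(\delta-2)s}\mbr(f)$.

Let $f\in C_c^\infty(X)$ with $\mbr(f)=0$, and let $\psi\in C_c^\infty(\br)$. All estimates in this subsection are uniform for $f$ and $\psi$ in bounded subsets of these spaces. Put
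\[
\Psi_s(y)=\Psi_s^{f,\psi}(y)=e^{(2-\delta)s}\int\psi(t)f(yu_ta_{-s})\,dt.
\]

\begin{lem}\label{mean}
There is $\kappa_1\in(0,1)$ such that, for $y$ in a compact set,
\[
\int_{-1}^1\ \sup_{|t|,|s'|\le1}|\Psi_s(yv_ru_ta_{s'})|\,dr\ll e^{-\kappa_1s}.
\]
\end{lem}

\begin{proof}
We first show that, for some $\kappa'>0$,
\begin{equation}\label{marstrand}
\int_{-1}^1\int_{-1}^1|\Psi_s(yd_\vartheta v_r)|^2\,dr\,d\vartheta\ll e^{-2\kappa's}.
\end{equation}
Let $\chi\in C_c^\infty(\br)$ equal $1$ on $[-1,1]$. Put $\phi(t+\iota r)=\psi(t)\chi(r)$ and
\[
F_\vartheta(z)=e^{(2-\delta)s}\phi(e^{-\iota\vartheta}z)\,f(yn_za_{-s}d_\vartheta).
\]
Multiplication by $e^{\iota\vartheta}$ preserves area. So the Fourier transform of $r\mapsto\chi(r)\Psi_s(yd_\vartheta v_r)$ is $\xi\mapsto\widehat F_\vartheta(\xi e_\vartheta)$, where the linear form $e_\vartheta$ takes $z$ to the $\iota$-component of $e^{-\iota\vartheta}z$. By Theorem \ref{mix}, this transform is $O(e^{-\kappa_0s}(1+|\xi|)^l)$. For a small $c>0$, the frequencies $|\xi|\le e^{cs}$ thus contribute an exponentially small amount to \eqref{marstrand}.

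The functions $F_\vartheta$ and $\partial_\vartheta F_\vartheta$ are $O(e^{(2-\delta)s})$, and are supported in a bounded part of the $O(e^{-s})$-neighborhood of $\Lambda_y$. By (G4), their absolute values have integral $O(\rho^\delta)$ over every ball of radius $\rho$. If $F$ is either function and $\Xi\ge1$, then
\[
\int_{\|\xi\|\le\Xi}|\widehat F(\xi)|^2d\xi\ll\Xi^2\iint e^{-\Xi^2|z-z'|^2}|F(z)F(z')|\,dz\,dz'\ll\Xi^{2-\delta}.
\]
By Sobolev's inequality in $\vartheta$, the same bound holds for $\sup_{|\vartheta|\le1}|\widehat F_\vartheta|^2$. The map $(\xi,\vartheta)\mapsto\xi e_\vartheta$ is injective for $\xi\neq0$, $|\vartheta|\le1$, and has Jacobian $|\xi|$. So the frequencies $|\xi|\asymp\Xi$ contribute $O(\Xi^{1-\delta})$. As $\delta>1$, summing over dyadic $\Xi\ge e^{cs}$ proves \eqref{marstrand}.

The measure $\mbr$ is invariant under $v_r$ and is multiplied by a constant under $d_\vartheta$. Integrating \eqref{marstrand} in $y$ gives, for compact $Q$,
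\begin{equation}\label{ltwo}
\int_Q|\Psi_s|^2\,d\mbr\ll_Qe^{-2\kappa's}.
\end{equation}

Now write $s=s_1+s_2$ with $s_2=c's$, where $c'>0$ is small. Fix $\psi_0\in C_c^\infty(\br)$ of integral one, and put $\Psi'=\Psi_{s_2}^{f,\psi_0}$. Convolving $\psi$ with $e^{s_1}\psi_0(e^{s_1}\cdot)$ changes it by $O(e^{-s_1})$. Using (G4) for this error, we get
\[
\int_{-1}^1|\Psi_s(yv_r)|\,dr\le e^{(2-\delta)s_1}\int_{-1}^1\int|\psi(t)|\,|\Psi'(yn_{t+\iota r}a_{-s_1})|\,dt\,dr+O(e^{-s_1}).
\]
By (G2), the points $yn_{t+\iota r}a_{-s_1}$ that contribute lie in a fixed compact set. On this set $|\Psi'|$ is at most
\[
f_1=\chi_1\cdot\big(e^{\kappa's_2}|\Psi'|^2+e^{-\kappa's_2}\big),
\]
where $\chi_1\geq0$ is a fixed smooth cutoff. We have $\mbr(f_1)\ll e^{-\kappa's_2}$ by \eqref{ltwo}, and $\|f_1\|_{C^l}\ll e^{O(s_2)}$. For small $c'$, Theorem \ref{mix} applied to $f_1$ gives $\int_{-1}^1|\Psi_s(yv_r)|\,dr\ll e^{-\kappa_1s}$.

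Finally, $\Psi_s(\cdot\,u_ta_{s'})$ and its derivatives $\partial_t$, $\partial_{s'}$, $\partial_t\partial_{s'}$ are finite sums of functions $\Psi_s^{f',\psi'}$, where $f',\psi'$ range over bounded sets and $\mbr(f')=0$. The supremum over $(t,s')$ is bounded by the integrals of the absolute values of these four functions over $[-1,1]^2$. The lemma follows.
\end{proof}

\begin{prop}\label{zero}
There is $\kappa_2\in(0,\alpha)$ such that for all $x\in X$ and $T\ge0$,
\[
\Big|\int_0^Tf(xu_t)\,dt\Big|\ll(1+T)^{\alpha-\kappa_2}.
\]
\end{prop}

\begin{proof}
Let $T$ be large, and let $\eta<\alpha$ be as in Proposition \ref{key} for $\cS=X$. Write $T=e^sT'$ with $e^{4s}=T'^{\,\eta}$. Take $\psi$ of integral one. Then
\begin{equation}\label{blocks}
\int_0^Tf(xu_t)\,dt=e^{\alpha s}\int_0^{T'}\Psi_s(xa_su_t)\,dt+O(e^s).
\end{equation}
We may assume that $\{t:f(xu_t)\ne0\}$ has diameter greater than $2e^s$. By (G2), the points $xa_su_t$ at which $\Psi_s\ne0$ then lie in a compact set $Q$ independent of $x$ and $T$. By \eqref{cover}, these times $t\in[0,T']$ have measure $O(T'^{\,\alpha+\ep})$, and $|\Psi_s|\ll e^{\ep s}$ everywhere.

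The function $\Psi_s$ is $O(e^{2s})$-Lipschitz. By Lemma \ref{mean} and Markov's inequality, the set $\cB=\{y\in Q:|\Psi_s(y)|>e^{-\kappa_1s/2}\}$ is therefore $(e^{-4s},\kappa_1/9)$-thin. By Proposition \ref{key}, the integral on the right of \eqref{blocks} is
\[
\ll_\ep e^{-\kappa_1s/2}\,T'^{\,\alpha+\ep}+e^{\ep s}\,T'^{\,\alpha-\ep_0}.
\]
It remains to take $\ep$ small.
\end{proof}

\subsection{Proof of Theorem \ref{equi}}\label{equisec}
Fix a non-negative $f_0\in C_c^\infty(X)$ with $\mbr(f_0)=1$, and put
\[
\sigma_x^s(I)=e^{(2-\delta)s}\int_If_0(xu_ta_{-s})\,dt=e^{-\alpha s}\int_{e^sI}f_0(xa_{-s}u_t)\,dt.
\]
For $0\le s'\le1$, the function $e^{(2-\delta)s'}f_0(\cdot\,a_{-s'})-f_0$ has mean zero. Proposition \ref{zero} gives
\[
|\sigma_x^{s+s'}(I)-\sigma_x^s(I)|\ll e^{-\alpha s}(1+e^s|I|)^{\alpha-\kappa_2}.
\]
So $\sigma_x(I)=\lim_{s\to\infty}\sigma_x^s(I)$ exists uniformly in $x$, and is bounded and uniformly continuous in $x$. We have
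\begin{equation}\label{scaling}
\sigma_{xu_t}(I)=\sigma_x(I+t),\qquad\sigma_{xa_s}(I)=e^{-\alpha s}\sigma_x(e^sI).
\end{equation}
Hence $\sigma_x(I)\ll|I|^\alpha$, and $\sigma_x$ is a Radon measure without atoms. It is supported in $\Lambda_x\cap\br$ by (G1). Comparing $\sigma_x$ with $\sigma^0_x$, and applying Proposition \ref{zero} to $f-\mbr(f)f_0$, we obtain for any $f\in C_c^\infty(X)$ and some $\kappa_2=\kappa_2(f)\in(0,\alpha)$,
\begin{equation}\label{first}
\int_If(xu_t)\,dt=\sigma_x(I)\,\mbr(f)+O(|I|^{\alpha-\kappa_2})\qquad(|I|\ge1).
\end{equation}
Theorem \ref{mix} shows that for intervals $I$ and $J$,
\begin{equation}\label{disint}
\ps_x(I+\iota J)=\int_J\sigma_{xv_r}(I)\,dr.
\end{equation}

The estimate \eqref{first} says nothing when $\sigma_x(I)<|I|^{\alpha-\kappa_2}$. To go further we study the closed set
\[
\cS_0=\{x\in X:\sigma_x=0\}.
\]

\begin{prop}\label{vanish}
The set $\cS_0$ is $H$-invariant. If it is non-empty, then $\alpha(\cS_0)\le\delta_0$.
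\end{prop}

\begin{proof}
By \eqref{disint} and continuity, $\sigma_x(I)=0$ if and only if $\ps_x(I+\iota[-\rho,\rho])=o(\rho)$ as $\rho\to0$. An element $h\in H$ preserves $\br\cup\{\infty\}$. Near a compact interval avoiding its pole, it is bi-Lipschitz and carries $\ps_{xh}$ to a measure comparable to $\ps_x$. So if $x\in\cS_0$, then $\sigma_{xh}$ is supported on at most one point, and hence vanishes.

Suppose $\alpha(\cS_0)>\delta_0$, and form $\cB_\rho$ as in Corollary \ref{notthin}, with $\cS=\cS_0$ and $\alpha''=0$. Fix $y\in X$, and let $E_y\subset[-1,1]$ be the set of $r$ appearing in the definition of thinness. If $E_y\ne\emptyset$, then $y$ lies in a fixed compact set. For $r\in E_y$, the point $yv_r$ is within $O(\rho)$ of $\cS_0$, and $\Lambda_y$ contains a point $z=t'+\iota r'$ with $|t'|\le2$ and $|r'-r|\ll\rho$.

Let $\rho\le\lambda\le1$. The point $y'=yn_za_{\log\lambda}$ lies on a geodesic ray towards a limit point, and so in a fixed compact set. Also $0\in\Lambda_{y'}$. By (G4) and \eqref{disint}, there is $|r''|\le1$ with $\sigma_{y'v_{r''}}([-1,1])\gg1$. By uniform continuity, the point
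\[
y'v_{r''}=y\,v_{r'+\lambda r''}\,u_{t'}a_{\log\lambda}
\]
is at distance $\gg1$ from $\cS_0$. But for every $r_1\in E_y$, the point $yv_{r_1}u_{t'}a_{\log\lambda}$ is within $O(\rho/\lambda)$ of $\cS_0$. Hence there are $c,C>0$ such that, for all $r\in E_y$ and $C\rho\le\lambda\le1$, the interval $[r-3\lambda,r+3\lambda]$ contains an interval of length $c\lambda$ disjoint from $E_y$.

So $E_y$ is porous at all these scales. This implies $\Leb(E_y)\le\rho^\theta$ for small $\rho$, with $\theta>0$ independent of $y$ and $\rho$. This contradicts Corollary \ref{notthin}.
\end{proof}

Fix $\ep>0$. By Proposition \ref{vanish} we can choose an integer $B$ with $B^\ep>100$ and $3\cN(y,[0,1],1/B)\le B^{\delta_0+\ep}$ for all $y\in\cS_0$. The {\it children} of a closed interval $J$ are its $B$ equal closed parts. We write $DJ$ for the concentric interval of length $D|J|$. Given $x$ and $D>1$, call $J$ {\it occupied} if $\dist(J,\Lambda_x)\le|J|$, and {\it rich} if $\sigma_x(DJ)\ge|J|^\alpha/D$.

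We claim that if $D$ is large, then for every $x$, an interval which is not rich has at most $B^{\delta_0+\ep}$ occupied children. By \eqref{scaling} we may take $J=[0,1]$. Suppose that $x_D$ are counterexamples with $D\to\infty$. More than $100$ children are occupied, so by (G3), applied after rescaling, the $x_D$ stay in a compact set. A limit point $y$ lies in $\cS_0$ by continuity. Being occupied is a closed condition, so more than $B^{\delta_0+\ep}$ children are occupied for $y$. This contradicts the choice of $B$. Fix such a $D$.

Let $f$, $x$ and $I$ be as in the theorem, with $T=|I|$ large. Let $C_f\ge1$ be the bound in (G1) for $\supp f$. An unoccupied interval of length at least $C_f$ contributes nothing to $\int f(xu_t)\,dt$ or to $\sigma_x$.

Apart from two end intervals of bounded length, $I$ is a union of $O(\log T)$ non-overlapping intervals $J$ with $|J|\ge C_f$ and $DJ\subset I$. Subdivide each of them repeatedly into children, stopping at any interval which is rich, or unoccupied, or of length at most $BC_f$. By the claim, the number of occupied intervals produced is
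\[
M\ll T^{\delta_0+\ep}\log T.
\]
Let $\mathcal J$ be the set of rich intervals at which we stop. They have $O(\log^2T)$ different lengths, and for each length the intervals $DJ\subset I$ have bounded overlap. Thus
\[
\sum_{J\in\mathcal J}|J|^\alpha\le D\sum_{J\in\mathcal J}\sigma_x(DJ)\ll\sigma_x(I)\log^2T.
\]
Apply \eqref{first} to every occupied interval at which we stop. With $\kappa=\kappa_2/\alpha$, H\"older's inequality gives
\[
\Big|\int_If(xu_t)\,dt-\sigma_x(I)\,\mbr(f)\Big|\ll M+\sum_{J\in\mathcal J}|J|^{\alpha-\kappa_2}+1\ll M+1+M^\kappa\big(\sigma_x(I)\log^2T\big)^{1-\kappa}.
\]
Since $\ep$ was arbitrary, this proves Theorem \ref{equi}. \qed

\subsection{Proof of Theorem \ref{main}}
Suppose $\rec(x)>\delta_0$. Since $\rec(x)\le\alpha(X)$, Lemma \ref{slice} gives $\delta-1>\delta_0$. There are a non-negative $f_1\in C_c^\infty(X)$, a number $\ep'>0$ and times $T_i\to\infty$ with $\int_{-T_i}^{T_i}f_1(xu_t)\,dt\ge T_i^{\delta_0+2\ep'}$. Theorem \ref{equi} for $f_1$ forces $\sigma_x([-T_i,T_i])\ge T_i^{\delta_0+\ep'}$ for large $i$. Applying it again, we get
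\begin{equation}\label{limit}
\frac1{\sigma_x([-T_i,T_i])}\int_{-T_i}^{T_i}f(xu_t)\,dt\longrightarrow\mbr(f)\qquad\text{for all }f\in C_c^\infty(X).
\end{equation}
If $\rec(\mu)>\delta_0$, then $\mu$ is conservative. Comparing \eqref{limit} with Hopf's ratio ergodic theorem at a $\mu$-generic point shows that $\mu$ is proportional to $\mbr$.

Conversely, assume $\delta-1>\delta_0$. We observe that
\begin{equation}\label{criterion}
\text{if }xa_{s_i}\to y\notin\cS_0\text{ for some }s_i\to+\infty,\text{ then }\rec(x)=\delta-1.
\end{equation}
Indeed, choose $C$ with $\sigma_y([-C,C])>0$. By continuity and \eqref{scaling}, $\sigma_x([-Ce^{s_i},Ce^{s_i}])\gg e^{(\delta-1)s_i}$, and Theorem \ref{equi} applies.

Let $\Omega=\{\G g:g(0),g(\infty)\in\Lambda\}$ be the support of the Bowen-Margulis-Sullivan measure. Given $y\in\Omega$, there is $r$ with $\sigma_{yv_r}\ne0$, by \eqref{disint}. For $t\in\supp\sigma_{yv_r}$ we then have $yv_ru_t\in\Omega\setminus\cS_0$. By mixing, almost every point of $\Omega$ has a dense forward $a_s$-orbit in $\Omega$, and $\mbr$-almost every $x$ is a translate of such a point by some $n_z$. So \eqref{criterion} gives $\rec(x)=\delta-1$ for $\mbr$-a.e.\ $x$. Thus $\mbr$ is conservative. By the first part, almost every ergodic component of $\mbr$ is proportional to $\mbr$, so $\mbr$ is ergodic. \qed

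\subsection{Proof of Theorem \ref{thick}}
Recall that $\supp\mbr=\{\G g:g(\infty)\in\Lambda\}$. By \eqref{limit} and Theorem \ref{main}, it suffices to prove that $x\in\supp\mbr$ and $\rec(x)>\delta_0$ whenever $xU$ is not closed, in (1), or is based at a buried point, in (2). In both cases we find a limit point $y$ of $xa_s$, as $s\to+\infty$, with
\[
\dim(\Lambda_y\cap\br)>\delta_0.
\]
Then $\alpha(X)>\delta_0$, so $\delta-1>\delta_0$ by Lemma \ref{slice}. Proposition \ref{vanish} gives $y\notin\cS_0$, and \eqref{criterion} completes the proof.

(1) As $xU$ is not closed, $xu_{t_i}$ is bounded for some $|t_i|\to\infty$, say with $t_i>0$. By (G1), $x\in\supp\mbr$. By (G1) and (G2), $xa_{\log t_i}$ subconverges to a point $y=(y_1,y_2)$ for which the two limit sets $\Lambda_{y_k}\cup\{\infty\}$ both contain $0$, $1$ and $\infty$.

A {\it gap} is a complementary interval of one of these two sets. If $\ell_*$ is small, the collar lemma shows that the geodesics spanning two gaps of the same set are far apart. This has two consequences. First, an interval $J$ meets at most one gap of length $\ge|J|/1000$ from each set. Second, after a cyclic permutation of $0,1,\infty$ by an element of $H$, the interval $[0,1]$ contains no gap of length $\ge1/10$. For otherwise three gaps would have geodesics at bounded distance from the center of the ideal triangle, and two of them would belong to the same set.

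Call $J$ {\it good} if it meets no gap of length $\ge|J|/10$. Cut a good interval into $100$ equal parts. At most two gaps of length $\ge|J|/1000$ meet $J$, and each meets at most $11$ parts. So at least $78$ parts are good. Starting from $[0,1]$, we obtain a Cantor set which avoids all gaps and has dimension $\log78/\log100>9/10$.

(2) Every limit point $y=\G g'$ of $xa_s$ lies in $\Omega$. If the circle $g'(\br\cup\{\infty\})$ does not separate $\Lambda$, it bounds a support plane of the convex hull of $\Lambda$. The geodesic of $y$ then lies in the boundary of the hull. If this held for all $y$, the ray of $x$ would approach the boundary of the hull. The components of this boundary are uniformly separated, so the ray would approach a single one, and its endpoint would not be buried. Hence the circle of some $y$ separates $\Lambda$. By \cite[\S3]{MMO2}, a separating circle meets the limit set of a convex cocompact acylindrical group in a set containing a uniformly perfect Cantor set. Such a set has positive dimension. \qed

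\subsection{Diophantine groups}\label{diosec}
It remains to justify the examples given in the introduction.

\begin{lem}\label{generic}
\leavevmode
\begin{enumerate}
\item If the matrices of $\G$ have algebraic entries, then $\G$ is Diophantine.
\item In case (R), fix $\G_2$ and let $\G_1$ vary in the Teichm\"uller space $\mathcal T$ of a surface with non-empty boundary, with free boundary lengths. In case (C), let $\G$ vary in a Schottky space $\mathcal T$. For almost every point of $\mathcal T$, the group $\G$ is Diophantine and $\delta_0=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An element of norm at most $T$ has word length $O(\log T)$. In a standard basis of $W$, the matrices of these elements have entries in a fixed number field, with a common denominator and all Galois conjugates of size $T^{O(1)}$. So every non-zero minor of the linear system $\{\gamma\cdot\bw=\bw:\gamma\in F\}$ has absolute value at least $T^{-O(1)}$. Cramer's rule for a non-zero minor of maximal size gives \eqref{dio}.

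(2) For a non-trivial element $\gamma$ of the varying free group, let $|\gamma|$ be its cyclic word length and $\lambda_\gamma$ its complex translation length. We regard $\lambda_\gamma$ as a holomorphic function on the universal cover of Schottky space, with imaginary part in $[0,2\pi)$ at a base point of $\mathcal T$. Locally uniformly $0<\operatorname{Re}\lambda_\gamma\ll|\gamma|$, so the functions $\lambda_\gamma/|\gamma|$ form a precompact family.

By shrinking the Schottky discs, we find a point of $\mathcal T$ at which every $\operatorname{Re}\lambda_\gamma/|\gamma|$ exceeds its value at the base point by at least $1$. So no function in the closure of the family is constant on the connected analytic manifold $\mathcal T$. Let $\varphi_\gamma=\lambda_\gamma$ in case (R) and $\varphi_\gamma=\operatorname{Im}\lambda_\gamma$ in case (C). By compactness, near any point of $\mathcal T$ each $\varphi_\gamma/|\gamma|$ has a directional derivative of bounded positive order which is uniformly bounded away from zero. The standard sublevel set estimate gives, on a neighborhood of that point,
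\[
\Leb\{|\varphi_\gamma-u|<\rho\}\ll\rho^c
\]
for some $c>0$, uniformly in $\gamma$ and $u\in\br$.

Let $\Sigma$ be the length spectrum of $\G_2$ together with $0$ in case (R), and $2\pi\mathbb Z$ in case (C). There are $e^{O(k)}$ conjugacy classes with $|\gamma|=k$, and $e^{O(k)}$ relevant $u\in\Sigma$. By the Borel-Cantelli lemma, almost everywhere $\dist(\varphi_\gamma,\Sigma)\gg e^{-O(|\gamma|)}$ for all $\gamma$.

In case (R), the eigenvalues of $(\gamma_1,\gamma_2)$ on $W$ are, up to sign, $e^{(\pm\lambda_{\gamma_1}\pm\lambda_{\gamma_2})/2}$. In case (C), those of $\gamma$ are $e^{\pm\operatorname{Re}\lambda_\gamma}$ and $e^{\pm i\operatorname{Im}\lambda_\gamma}$. So every non-central $\gamma\in\G$ satisfies $|\det(\gamma-1)|\gg\|\gamma\|^{-O(1)}$ on $W$, and hence $\|\bw\|\ll\|\gamma\|^{O(1)}\|\gamma\cdot\bw-\bw\|$. Central elements act by $\pm1$. This proves \eqref{dio}. It also shows that each $g^{-1}\G g\cap H$ is central, so $\delta_0=0$.
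\end{proof}

\begin{thebibliography}{MMO2}

\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, {\it Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem[Bu]{Bu} M. Burger, {\it Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990).

\bibitem[CK]{CK} I. Choi and D. M. Kim, {\it Classification of horospherical invariant measures in higher rank: the full story}, arXiv:2601.22668.

\bibitem[JS]{JS} X. Jin and T. Sahlsten, {\it Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.

\bibitem[LO]{LO} M. Lee and H. Oh, {\it Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends}, Geom. Topol. 28 (2024).

\bibitem[LMW]{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, {\it Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. 204 (2026).

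\bibitem[MS]{MS} F. Maucourant and B. Schapira, {\it On topological and measurable dynamics of unipotent frame flows for hyperbolic manifolds}, Duke Math. J. 168 (2019).

\bibitem[MMO1]{MMO1} C. McMullen, A. Mohammadi and H. Oh, {\it Horocycles in hyperbolic 3-manifolds}, Geom. Funct. Anal. 26 (2016).

\bibitem[MMO2]{MMO2} C. McMullen, A. Mohammadi and H. Oh, {\it Geodesic planes in the convex core of an acylindrical 3-manifold}, Duke Math. J. 171 (2022).

\bibitem[Mi]{Mi} N. Miller, {\it Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds}, arXiv:2610.23594.

\bibitem[MO1]{MO1} A. Mohammadi and H. Oh, {\it Ergodicity of unipotent flows and Kleinian groups}, J. Amer. Math. Soc. 28 (2015).

\bibitem[MO2]{MO2} A. Mohammadi and H. Oh, {\it Classification of joinings for Kleinian groups}, Duke Math. J. 165 (2016).

\bibitem[MO3]{MO3} A. Mohammadi and H. Oh, {\it Invariant Radon measures for unipotent flows and products of Kleinian groups}, arXiv:1510.03504.

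\bibitem[Or]{Or} T. Orponen, {\it On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.

\bibitem[Ra1]{Ra1} M. Ratner, {\it On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[Ra2]{Ra2} M. Ratner, {\it Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Ro]{Ro} T. Roblin, {\it Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem[SW]{SW} P. Sarkar and D. Winter, {\it Exponential mixing of frame flows for convex cocompact hyperbolic manifolds}, Compos. Math. 157 (2021).

\bibitem[Sh]{Sh} P. Shmerkin, {\it On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).

\bibitem[SU]{SU} P. Shmerkin and S. Usuki, {\it Markov-driven self-similar measures and non-homogeneous slicing}, arXiv:2611.00962.

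\bibitem[Su]{Su} D. Sullivan, {\it Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem[Wi]{Wi} D. Winter, {\it Mixing of frame flow for rank one locally symmetric spaces and measure classification}, Israel J. Math. 210 (2015).

\bibitem[Wu1]{Wu1} M. Wu, {\it A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019).

\bibitem[Wu2]{Wu2} M. Wu, {\it Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.

\end{thebibliography}

\end{document}
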